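\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\hAut}{\operatorname{hAut}}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\ch}{\mathcal H}
\newcommand{\ci}{\mathcal I}
\newcommand{\ck}{\mathcal K}
\newcommand{\cm}{\mathcal M}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\newcommand{\cy}{\mathcal Y}
\newcommand{\QS}{\Omega_0^\infty S^\infty}

\begin{document}

\centerline{\large The nonabelian $K$-theory of a group and the}
\centerline{\large stable homology of automorphisms of free products}
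\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We compute the nonabelian $K$-groups of an arbitrary group $G$ in all degrees. We also compute the stable homology of $\Aut(G*F_n)$ for every finitely generated $G$. Both computations are made with categories of graphs and forest collapses.

Let $F_n$ be free on $x_1,\dots,x_n$, and let $\Phi_n(G)$ be the group of automorphisms of $G*F_n$ which fix $G$ pointwise. Those which also commute with the projection $G*F_n\to G$ form a subgroup $\GL_n(G)$, a nonabelian version of $\GL_n(\Z G)$. Writing $\infty$ for direct limits over $n$, the nonabelian $K$-groups of $G$ are
$$KN_i(G)=\pi_i(B\GL_\infty(G)^+),\qquad i\ge1.$$
This theory was introduced by Kiralis \cite{K1} for the study of pseudo-isotopies of 3-manifolds; see also \cite{KKM}. In \cite{K2} he showed that $KN_3(1)$ is cyclic of order 24. Galatius \cite{Ga} proved that the inclusion of the symmetric group $\Sigma_\infty$ in $\Aut(F_\infty)$ is a homology isomorphism, which gives all the groups $KN_i(1)$. For other $G$ we know only of work in degrees one and two, by generators and relations.

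Our first result, contained in Theorem \ref{main}, is that for every group $G$
$$KN_i(G)\cong\pi_i^S(BG_+),$$
the stable homotopy group of $BG$ with a disjoint basepoint. More precisely, the automorphisms $x_i\mapsto g_ix_{\pi(i)}g_i^{-1}$ form a subgroup $G\wr\Sigma_n$ of $\GL_n(G)$, and
$$H_i(G\wr\Sigma_n)\cong H_i(\GL_n(G)),\qquad H_i(\Sigma_n)\cong H_i(\Phi_n(G))$$
for $n\ge2i+2$. Nothing is assumed about $G$, and torsion is allowed. It follows that the nonabelian theory contributes nothing to any higher Whitehead group of $G$.

For the second result, let $G_1*\dots*G_k*F_m$ be the Grushko decomposition of a finitely generated group $G$, and let $\ch$ be the monoid of homotopy equivalences of $BG_1\sqcup\dots\sqcup BG_k$. We show that
$$H_*(\Aut(G*F_\infty))\cong H_*(\QS\times B\ch).$$
For example, $\Aut(\Z^2*F_\infty)$ has rational cohomology in degree $2w-3$ of the same dimension as the space of cusp forms of weight $w$. The formula also gives the stable homology, with 2 inverted, of the mapping class groups of any closed oriented 3-manifold under connected sum with $S^1\times S^2$. For $\Aut(G*F_n)$ we treat only the limit and give no stable range.

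Homological stability for automorphisms of free products was proved in many cases by Hatcher and Wahl \cite{HW2} and by Collinet, Djament and Griffin \cite{CDG}. Hatcher and Wahl \cite{HW1} also showed that adding boundary circles to a graph does not change the stable homology; this is Lemma \ref{Pi} below for infinite cyclic groups. Randal-Williams \cite{RW2} used a version of Galatius's theorem for graphs mapping to a background space. Our first result can be read as saying that an assembly map for algebraic theories, of the kind studied by Bohmann and Szymik \cite{BS}, is an equivalence.

Galatius's theorem is an input here, and we do not adapt its proof. In \S\ref{attach} we attach graphs to a space and show that the space can be shrunk to a point without changing the stable homology. This is used in \S\ref{split} to replace wedge sums of graphs by filtrations. In \S\ref{cycles} we show that a graph with a cycle missing the basepoint has a contractible space of filtrations. The other graphs have only trivial covers, and this reduces $G$ to the trivial group. The stable range is found in \S\ref{stab}, and free products are treated in \S\ref{free}.

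The plan of \S\ref{split} and \S\ref{cycles} is modeled on Waldhausen's comparison of sums with filtrations and his treatment of simple maps \cite[\S\S1.8, 3.2]{W}. Those arguments use suspensions and mapping cylinders, which are not available in dimension one. The idea of filtering graphs in a Waldhausen category, with cycles away from the basepoint as the difficulty, appears in a remark in \cite[\S2.4]{K2}.

\section{Preliminaries}

Homology has integer coefficients unless others are shown. We identify a category with its nerve. We freely use Quillen's Theorem A, and Thomason's identification of a Grothendieck construction with a homotopy colimit.

\subsection{$G$-graphs}
A graph is a 1-dimensional $CW$-complex, regarded combinatorially, so each edge has two half-edges. Loops, multiple edges and vertices of any valence are allowed. A \emph{$G$-graph} is a connected graph $X$ with a base vertex $*$ and an action of $G$ which fixes $*$ and permutes the other vertices, and the edges, freely with finitely many orbits. A \emph{subgraph} of $X$ is required to be connected and invariant and to contain $*$. We write $X^\circ$ for the space $(X-*)/G$.

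A \emph{forest} in $X$ is an invariant set of edges whose image in $X/G$ contains no cycle. Its components are those of the graph formed by these edges and all the vertices of $X$. A \emph{collapse} $X\to X'$ is an equivariant map which shrinks each component of a forest to a vertex and is otherwise an isomorphism. Let $\cc(G)$ be the category of $G$-graphs and collapses.

The half-edges at $*$ are called \emph{legs}. They form a free $G$-set $L(X)$ with finitely many orbits. A collapse $X\to X'$ induces a map $L(X')\to L(X)$ as follows. A leg of $X'$ comes from a half-edge $h$ of $X$ whose vertex is joined to $*$ by a unique path in the forest. It is sent to the leg on this path, or to $h$ if the path is constant. This makes $L$ a contravariant functor.

\subsection{Filtered graphs}
Let $\cs_m(G)$ be the category whose objects are $G$-graphs with a chain of subgraphs $*=X_0\subset X_1\subset\dots\subset X_m$. A morphism is a collapse $X_m\to X_m'$ which restricts to collapses $X_j\to X_j'$. Thus $X_j'$ is the image of $X_j$, and each component of the forest meets each $X_j$ in a connected or empty set. It is equivalent to ask that the edges of the forest give a forest in each $X_j/X_{j-1}$.

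These categories form a simplicial category with $\cs_1(G)=\cc(G)$. The face $d_0$ divides by $X_1$, the face $d_j$ omits $X_j$ for $j>0$, and degeneracies repeat a term. The simplicial identities hold strictly if the cells of a quotient, other than $*$, are regarded as cells of the original graph.

Wedge sum makes each $\cs_m(G)$ symmetric monoidal. For a symmetric monoidal category $\ce$, let $K(\ce)$ be Segal's spectrum \cite{S}. The functor $K$ commutes with realizations and direct limits. We use two standard facts about it. The group completion theorem \cite{MS} says that
$$H_*(\Omega^\infty K(\ce))=H_*(\ce)[(\pi_0\ce)^{-1}].$$
The Barratt--Priddy--Quillen--Segal theorem \cite{S} says that if $\ce$ is the free symmetric monoidal groupoid on a groupoid $\ci$, then the natural map $\Sigma^\infty\ci_+\to K(\ce)$ is an equivalence.

\subsection{The space $\cm_m(A)$}
For a simplicial $G$-set $A$ and $m\ge1$, let
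$$\cm_m(A)=\hocolim_{X_\bullet\in\cs_m(G)}\Map^G(L(X_m),A).$$
A point is a filtered graph which has been cut open at $*$ and had its legs attached to $A$. If $A$ is a set, $\cm_m(A)$ is a category. In general it is the realization of $p\mapsto\cm_m(A_p)$. Union along $A$ makes it an $E_\infty$-space, naturally in $A$. Note that $\cm_m(*)=\cs_m(G)$. When $G=1$ and $m=1$ we write $\cm(A)$.

Suppose $A$ is pointed. For a vertex $a$, let $e_a\in\pi_0\cm_m(A)$ be the class of a single orbit of edges, in filtration one, joining each $ga$ to the basepoint. Put $\sigma=e_*$. Multiplication by $\sigma$ adds an orbit of loops.

\subsection{Trees}
Let $G_0,\dots,G_k$ be any groups, possibly trivial, and put $\Lambda=G_0*\dots*G_k*F_n$. Consider simplicial trees on which $\Lambda$ acts with finite quotient and freely on the edges. We require chosen vertices $v_0,\dots,v_k$, in distinct orbits, with stabilizers $G_0,\dots,G_k$. Vertices in these orbits are \emph{special}, and all other vertices must have trivial stabilizer. These trees, with the equivariant collapses which preserve each $v_i$, form a category $\ct$.

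A tree is \emph{reduced} if each nonspecial vertex has valence at least three. Each edge of a tree divides the special vertices into two sets. In a reduced tree both sets are nonempty, and they determine the edge. So the isomorphism classes of reduced trees form a poset $\ck$ under collapse.

We use the following theorem of Guirardel and Levitt \cite{GL}, which extends that of Culler and Vogtmann \cite{CV}. If each $G_i$ is finitely generated, freely indecomposable and not cyclic, then $\ck$ is contractible. In this case $\ck$ is the spine of their outer space.

Put $A=BG_0\sqcup\dots\sqcup BG_k$. Consider the spaces $Y$ obtained from $A$ by attaching finitely many 0-cells and 1-cells, and in which every component meets $A$. Let $\cy(A)$ be the groupoid of these spaces and the homotopy classes, rel $A$, of equivalences rel $A$.

\begin{prop}\label{model}
For all $G_0,\dots,G_k$, both $\ct$ and $\ck$ are contractible, and $\cm(A)\simeq\cy(A)$. For every $G$,
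$$\cm(BG)\simeq\coprod_nB\Phi_n(G),\qquad\cc(G)\simeq\coprod_nB\GL_n(G).$$
\end{prop}

\begin{proof}
We first show that $\ct\simeq\ck$. Restricting a tree to the convex hull of its special vertices and erasing the nonspecial bivalent vertices defines a functor $\ct\to\ck$. Fix a reduced tree $T_0$ and consider the trees whose reduction collapses to $T_0$. In each of them, collapse every edge whose division of the special vertices does not occur in $T_0$. This is a natural retraction onto the category of subdivisions of $T_0$. That category is a product, over the edge orbits, of copies of the category of nontrivial oriented paths and collapses. The latter is opposite to the category of nonempty finite ordered sets and order-preserving injections, which is contractible. So Theorem A applies.

Now regard $A$ as a groupoid, so that $\cm(A)$ is a category. Attaching a graph to $A$ defines a functor $\cm(A)\to\cy(A)$. Let $Y$ be connected, with fundamental group $\Lambda$. An object of the comma category over $Y$ gives a tree in $\ct$: pass to the universal cover and shrink each lift of each $BG_i$ to a point. The inverse construction is the quotient graph of groups. So the comma category is equivalent to $\ct$. For disconnected $Y$ it is a product of such categories. Since $\cy(A)$ is a groupoid, the comma categories are the homotopy fibers. Hence $\cm(A)\to\cy(A)$ is an equivalence whenever the theorem of Guirardel and Levitt applies.

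This functor is natural in the $G_i$, and both sides commute with direct limits. Every group is a direct limit of finitely generated groups $H$. Each $H$ is a retract of $H\times\Z^2$, which is freely indecomposable and not cyclic. So the functor is always an equivalence, and its homotopy fibers $\ct$ are always contractible. Taking $k=0$ gives the formula for $\cm(BG)$.

Finally, send a $G$-graph $X$ to $\pi_1(X)\rtimes G$, with its inclusion of $G$ and its projection to $G$. Collapsing a maximal forest shows that this is isomorphic to some $G*F_n$ with the standard inclusion and projection. We obtain a functor from $\cc(G)$ to a groupoid with automorphism groups $\GL_n(G)$. Its comma categories are equivalent to $\ct$, with $k=0$, by passing to universal covers. The inverse divides a tree by the kernel of the projection.
\end{proof}

\section{Eliminating the attaching space}\label{attach}

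Fix $G$ and $m$. In this section simplicial $G$-sets are pointed, and free away from the basepoint. Let $R(A)$ be the commutative ring spectrum $(H\Z\wedge\cm_m(A)_+)[\sigma^{-1}]$, so that
$$\pi_*R(A)=H_*(\cm_m(A))[\sigma^{-1}].$$
A map $R\to R'$ of commutative ring spectra is the \emph{localization} at a set $U\subset\pi_0R$ if it induces an isomorphism $(\pi_*R)[U^{-1}]\to\pi_*R'$. Our goal is the next theorem.

\begin{theorem}\label{shrink}
We have $e_a^2=e_a\sigma$ for every vertex $a$ of $A$. If $A_1\subset A$ is a pointed invariant simplicial subset, then $R(A)\to R(A/A_1)$ is the localization at the classes $e_a$, where $a$ ranges over the vertices of $A_1$.
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{discrete}
The theorem holds when $A$ is a set.
\end{lemma}

\begin{proof}
By iterating and passing to a direct limit, we may assume that $A_1$ consists of $*$ and one free orbit $Ga$. Let $q\colon A\to A/A_1$ be the quotient map and $j$ its obvious section. We use the same letters for the induced functors.

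Given an object $Y$ of $\cm_m(A)$, define $Y^\sharp$ as follows. Add an orbit of new vertices $ga'$ and join each of them by one edge to $ga$ and by another to $*$. Place all the new cells in filtration one. Then move each leg of $Y$ which was attached at $ga$ to $ga'$. A forest in $Y$ remains a forest in $Y^\sharp$, compatibly with the filtrations, so this is a functor.

Collapsing the edges from $ga'$ to $ga$ gives $Y$ together with the edges $e_a$. Collapsing the edges from $ga'$ to $*$ gives $jq(Y)$ together with the edges $e_a$. Both collapses are natural in $Y$. Hence
$$e_ax=e_a\,jq(x)\qquad\text{for all }x\in H_*(\cm_m(A)).$$
Taking $x=e_a$ gives $e_a^2=e_a\sigma$. Once $e_a$ is inverted, $jq$ is the identity. Also $qj$ is the identity and $q(e_a)=\sigma$, so the lemma follows.
\end{proof}

\begin{lemma}\label{real}
Let $R_\bullet\to R_\bullet'$ be a map of simplicial commutative ring spectra which in each degree $p$ is the localization at a set $U_p$. Then its realization is the localization at the union of the images of the $U_p$.
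\end{lemma}

\begin{proof}
A map $R\to R'$ is the localization at $U$ exactly when it has the following property. For every commutative ring spectrum $R''$, the map $\Map(R',R'')\to\Map(R,R'')$ is an equivalence onto the components consisting of maps which invert $U$. Also, the realization of the underlying spectra is the colimit in commutative ring spectra. For these facts see \cite[\S\S3.2.3, 7.2.3]{L}. Now take the limit over $p$ of the mapping spaces.
\end{proof}

\begin{proof}[Proof of \ref{shrink}]
The spectrum $R(A)$ is the realization of the $R(A_p)$, and likewise for $A/A_1$. Apply the two lemmas. For a $p$-simplex $a$, the image of $e_a$ in $\pi_0\cm_m(A)$ is the class associated with any vertex of $a$.
\end{proof}

If $A$ is connected, then $e_a=\sigma$ for all $a$. Taking $A_1=A$ gives the following.

\begin{cor}\label{conn}
If $A$ is connected, then $\cm_m(A)\to\cs_m(G)$ induces an isomorphism on homology after $\sigma$ is inverted.
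\end{cor}

Applied to $\cm(BG)$, this and Proposition \ref{model} give our first computation.

\begin{cor}\label{Phi}
For every group $G$, the inclusion $\Aut(F_\infty)\to\Phi_\infty(G)$ is a homology isomorphism.
\end{cor}

\section{Splitting the filtrations}\label{split}

Including the 1-skeleton of the realization gives a map
$$\Sigma K(\cc(G))\longrightarrow|m\mapsto K(\cs_m(G))|.$$

\begin{theorem}\label{deloop}
This map is an equivalence.
\end{theorem}

In a filtered graph the later stages are attached to the vertices of the first stage. To apply Corollary \ref{conn} we must first allow them to slide along its edges.

Let $V(X)$ be the vertex set of a $G$-graph $X$. Let $N(X)$ be the category whose objects are the cells of $X$, with a morphism from an edge to a vertex for each half-edge. Its nerve is the barycentric subdivision of $X$. A collapse induces a functor on $N$, which is a homotopy equivalence.

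\begin{lemma}\label{slide}
For each $l\ge0$, the map
$$\hocolim_{X\in\cc(G)}V(X)^l\longrightarrow\hocolim_{X\in\cc(G)}N(X)^l$$
is a homotopy equivalence.
\end{lemma}

\begin{proof}
We replace one factor $V$ by $N$ at a time. Let $\cd$ be the Grothendieck construction of $V^j\times N$. An object is a graph with $j$ marked vertices and a marked cell $c$. A morphism $(X,c)\to(X',c')$ is a collapse $f$ preserving the marked vertices, together with a morphism $f(c)\to c'$ in $N(X')$. Let $\cd_0$ be the full subcategory on which $c$ is a vertex. The remaining factors $N$ take all morphisms to homotopy equivalences, so it suffices to show that $\cd_0\to\cd$ is a homotopy equivalence.

Let $\cd_1$ be the full subcategory on which $c$ is either a vertex or an edge whose orbit is a forest. Suppose that $x=(X,c)\in\cd_1$ and that $c$ is an edge, with ends $v_+$ and $v_-$. The nerve of $x/\cd_0$ is the union of the nerves of $(X,v_+)/\cd_0$ and $(X,v_-)/\cd_0$. Each of these categories has an initial object. Their intersection consists of the morphisms which collapse $c$, and the collapse of the orbit of $c$ is initial among those. So $x/\cd_0$ is contractible, and $\cd_0\simeq\cd_1$.

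Now let $x$ be an object of $\cd$ not in $\cd_1$. If $y\to x$ is a morphism, then the marked cell of $y$ is an edge which is not collapsed. Define $s(y)$ by cutting each edge in its orbit into three and marking the middle third. Then $s(y)\in\cd_1$. Collapsing the outer thirds gives $s(y)\to y$, and $y\to x$ induces $s(y)\to s(x)$. The natural transformations $y\leftarrow s(y)\to s(x)$ contract $\cd_1/x$. So $\cd_1\simeq\cd$.
\end{proof}

\begin{lemma}\label{add}
For $m\ge2$, the functor $X_\bullet\mapsto(X_1,X_\bullet/X_1)$ induces an equivalence
$$K(\cs_m(G))\longrightarrow K(\cc(G))\times K(\cs_{m-1}(G)).$$
\end{lemma}

\begin{proof}
A filtered graph is specified by $X_1$, by the filtered graph $Z_\bullet=X_\bullet/X_1$, and by an equivariant map $L(Z_{m-1})\to V(X_1)$ which attaches the legs. A morphism is a pair of morphisms, one of $X_1$ and one of $Z_\bullet$, carrying one attaching map to the other. Thus
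$$\cs_m(G)\simeq\hocolim_{Z_\bullet}\,\hocolim_{X_1}\,\Map^G(L(Z_{m-1}),V(X_1)).$$
For fixed $Z_\bullet$ the set of attaching maps is a finite power of $V(X_1)$. So by Lemma \ref{slide} we may replace $V$ with $N$. Exchanging the two colimits gives
$$\cs_m(G)\simeq\hocolim_{X_1\in\cc(G)}\cm_{m-1}(N(X_1)).$$
The functor in the statement is induced by the maps $N(X_1)\to*$. Since $N(X_1)$ is connected, it is a bijection on components. By Corollary \ref{conn} and the spectral sequence of the homotopy colimit, it is a homology isomorphism after inverting the class of an orbit of loops in filtration two. It remains one after inverting all the components. The group completion theorem now gives a homology equivalence of infinite loop spaces, and hence an equivalence of the connective spectra.
\end{proof}

\begin{proof}[Proof of \ref{deloop}]
By induction, the successive quotients give equivalences $K(\cs_m(G))\simeq K(\cc(G))^m$. So the simplicial abelian group $\pi_qK(\cs_\bullet(G))$ is the nerve of $\pi_qK(\cc(G))$. Its normalized chain complex is this group in degree one and zero elsewhere. The spectral sequence of the realization gives the theorem.
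\end{proof}

\section{Eliminating cycles}\label{cycles}

The functor $X\mapsto G_+\wedge X$ takes a graph to a wedge of copies of it indexed by $G$. Right multiplication is an action of $G$ on this functor by monoidal natural automorphisms. It therefore defines assembly maps
$$\alpha\colon BG_+\wedge K(\cs_m(1))\longrightarrow K(\cs_m(G)),$$
compatible with faces and degeneracies.

\begin{theorem}\label{assembly}
For every group $G$, the map
$$\alpha\colon BG_+\wedge K(\cc(1))\to K(\cc(G))$$
is an equivalence.
\end{theorem}

Fix $p\ge0$. A \emph{string} is a $G$-graph $X$ with forests $\varnothing=E_0\subset E_1\subset\dots\subset E_p$. The components of the $E_i$ are called its \emph{fibers}. Any two fibers are nested or disjoint. A \emph{substring} is a subgraph which meets each fiber in a connected or empty set. The \emph{size} of $X$ is its number of edge orbits. We call $X$ \emph{indecomposable} if $X^\circ$ is nonempty and connected.

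Let $P(X)$ be the poset of substrings other than $*$ and $X$. The first case in the proof of the next lemma is the usual complementation argument for posets \cite{B}.

\begin{lemma}\label{poset}
If $X$ is indecomposable and $X^\circ$ contains a cycle, then $P(X)$ is contractible.
\end{lemma}

\begin{proof}
Substrings of $X$ correspond to substrings of $X/G$, so we may assume $G=1$. Let $T$ be the component of $E_p$ containing $*$. Every fiber is contained in $T$ or disjoint from it.

\vskip3pt\noindent{\it Case 1.} Assume $T\ne*$. Since $T$ is a tree, it is not all of $X$, and so $T\in P(X)$. If $Y$ is a substring, then so are $Y\cap T$ and $Y\cup T$. Let $P'$ consist of those $Y\in P(X)$ with $Y\cup T\ne X$. The inclusions $Y\subset Y\cup T\supset T$ contract $P'$.

Let $Y$ be an element of $P(X)$ not in $P'$. Then $Y\cap T\ne*$, since otherwise $X$ would be the wedge of $Y$ and $T$. Suppose $Y'\in P'$ is contained in $Y$. Then $Y'\cup(Y\cap T)$ is a substring, because it agrees with $Y$ on the fibers in $T$ and with $Y'$ on the others. Its union with $T$ is $Y'\cup T$, so it lies in $P'$. The inclusions
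$$Y'\subset Y'\cup(Y\cap T)\supset Y\cap T$$
thus contract the poset of elements of $P'$ below $Y$. By Theorem A, $P'\simeq P(X)$.

\vskip3pt\noindent{\it Case 2.} Assume $T=*$. Let $W$ be the union of the edges at $*$ and the components of $E_p$ which they meet. Every fiber is contained in $W$ or disjoint from it, so $W$ is a substring. Every cycle of $W$ passes through $*$, so $W\ne X$.

For $Y\in P(X)$, let $r(Y)$ be the component of $Y\cap W$ containing $*$. It contains the edges of $Y$ at $*$, so it is not $*$. The intersection of $Y$ with a fiber in $W$ is connected or empty, and so is contained in $r(Y)$ or disjoint from it. Thus $r(Y)\in P(X)$. The inclusions $Y\supset r(Y)\subset W$ contract $P(X)$.
\end{proof}

\begin{proof}[Proof of \ref{assembly}]
Let $\cs_{m,p}(G)$ be the groupoid of sequences of $p$ composable morphisms in $\cs_m(G)$ and their isomorphisms. The realization of $p\mapsto\cs_{m,p}(G)$ is naturally equivalent to $\cs_m(G)$; see \cite[Lemma 1.6.5]{W}. By Theorem \ref{deloop} it is therefore enough to show, for each fixed $p$, that
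\begin{equation}\label{levelp}
BG_+\wedge|m\mapsto K(\cs_{m,p}(1))|\longrightarrow|m\mapsto K(\cs_{m,p}(G))|
\end{equation}
is an equivalence.

Up to equivalence, an object of $\cs_{m,p}(G)$ is a string $X$ with a chain of substrings $*=Y_0\subset\dots\subset Y_m=X$. Forests and substrings in a wedge are wedges of forests and substrings. So $\cs_{m,p}(G)$ is the free symmetric monoidal groupoid on the objects for which $X$ is indecomposable. Let $\ci_{m,r}(G)$ be the groupoid of such objects of size $r$. Let $\ce_{m,r}$ consist of the wedges of indecomposables of size at most $r$. Faces do not increase size, so the $\ce_{\bullet,r}$ form an exhaustive filtration by simplicial monoidal subgroupoids. The assembly map respects it.

The objects of total size at most $r$ form a simplicial subgroupoid of $\ce_{\bullet,r}$. Dividing its nerve by that of its intersection with $\ce_{\bullet,r-1}$ leaves $\ci_{\bullet,r}(G)_+$. We obtain a map of simplicial spectra
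$$\Sigma^\infty\ci_{\bullet,r}(G)_+\longrightarrow K(\ce_{\bullet,r})/K(\ce_{\bullet,r-1}).$$
It is an equivalence in each degree by the Barratt--Priddy--Quillen--Segal theorem. On the left, a face is the basepoint whenever it changes the string $X$, since it then lowers the size.

It follows that the $r$th filtration quotient of the right side of \eqref{levelp} is the suspension spectrum of
\begin{equation}\label{piece}
\bigvee_XD(X)_{h\Aut(X)}.
\end{equation}
Here $X$ ranges over the isomorphism classes of indecomposable strings of size $r$, and the homotopy orbits are pointed. The space $D(X)$ is the nerve of the poset of all substrings, modulo the chains which omit $*$ or omit $X$. It is a double suspension of $P(X)$. By Lemma \ref{poset}, only the strings with $X^\circ$ contractible contribute to \eqref{piece}.

If $X^\circ$ is contractible, then the principal $G$-bundle $X-*\to X^\circ$ is trivial. Thus $X\cong G_+\wedge X'$, where $X'=X/G$, and
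$$\Aut(X)=G\times\Aut(X'),\qquad D(X)=D(X').$$
These strings $X$ correspond bijectively to the strings $X'$ which contribute for the trivial group. So \eqref{levelp} is an equivalence on each filtration quotient, and hence an equivalence.
\end{proof}

\begin{cor}\label{GLinf}
There is an equivalence $\Sigma^\infty BG_+\simeq K(\cc(G))$, and the inclusion $G\wr\Sigma_\infty\to\GL_\infty(G)$ is a homology isomorphism.
\end{cor}

\begin{proof}
By Galatius's theorem and Proposition \ref{model}, the map from the sphere spectrum to $K(\cc(1))$ given by a single loop is an equivalence. Smash it with $BG_+$ and compose with $\alpha$. The resulting equivalence is induced by the monoidal functor which takes a free $G$-set with finitely many orbits to the wedge of loops which it indexes. On automorphism groups this functor is the inclusion $G\wr\Sigma_n\to\GL_n(G)$. Apply the group completion theorem.
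\end{proof}

\section{Stability}\label{stab}

Let $J_n$ denote either $\Phi_n(G)$ or $\GL_n(G)$.

\begin{theorem}\label{stability}
The group $H_i(J_n,J_{n-1})$ vanishes for $2i<n$. Hence $H_i(J_n)\cong H_i(J_\infty)$ for $n\ge2i+2$.
\end{theorem}

We adapt the argument of Hatcher and Vogtmann \cite{HV1} for $G=1$. Let $\ck_n$ be the contractible poset of reduced trees for $G*F_n$. The \emph{degree} of a tree is $2n$ minus the valence of the base vertex of its quotient graph. An edge is \emph{inner} if neither of its ends is special. A collapse of inner edges preserves the degree, and any other collapse lowers it. Let $\ck_n^d$ be the subposet of trees of degree at most $d$.

The Degree Theorem of \cite{HV1} says that $\ck_n^d$ is $(d-1)$-connected when $G=1$. It does not matter here whether separating edges are allowed, since collapsing them is a retraction which does not raise the degree.

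Let $\bar T$ be the result of collapsing all the inner edges of a reduced tree $T$. Its quotient graph of groups has some number $r$ of loops at the base vertex. The $j$th of its other vertices has a free vertex group, of rank $g_j$ say, and is joined to the base vertex by $l_j\ge1$ edges. We have
$$\deg T=\sum_j(2g_j-2+l_j),\qquad n-r=\sum_j(g_j+l_j-1).$$
Since $l_j\ge3$ when $g_j=0$, comparing terms gives
\begin{equation}\label{rank}
n-r\le2\deg T.
\end{equation}

The relative chain complex of $(\ck_n^d,\ck_n^{d-1})$ has a basis of chains $T_0>\dots>T_p$ with $\deg T_0=d$. It is the direct sum of subcomplexes $C(\bar T)$, one for each value of $\bar T_0$.

\begin{lemma}\label{local}
The complex $C(\bar T)$ has no homology in dimensions less than $d$.
\end{lemma}

\begin{proof}
To give $T_0$ is to give, for each $j$, a free cocompact action of the $j$th vertex group on a tree, with $l_j$ orbits of attaching points for the adjacent edges, such that the result is reduced. To give the rest of the chain is to give an increasing sequence of forests in the quotient graph of $T_0$. Neither these data nor the boundary map involve $G$. So $C(\bar T)$ depends up to isomorphism only on the numbers $g_j$ and $l_j$. The same numbers occur for the trivial group, where the claim follows from the Degree Theorem.
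\end{proof}

\begin{proof}[Proof of \ref{stability}]
Compute $H_*(J_n)$ as the equivariant homology of $\ck_n$, filtered by degree. Stabilization adds a loop and preserves the filtration. The $d$th filtration quotient has homology the sum, over the orbits of trees $\bar T$ of degree $d$, of the homology of the stabilizer with coefficients in $C(\bar T)$.

Deleting the $r$ loops of $\bar T$ leaves a graph of groups $c$ of rank $n_c=n-r$. In the case of $\GL_n(G)$ we include in $c$ its projection to $G$, and choose the free generators belonging to the loops in the kernel of the projection. The orbit of $\bar T$ is determined by the isomorphism class of $c$. Its stabilizer is $J_c\times(J_1\wr\Sigma_r)$, where $J_c$ is the stabilizer of $c$ in $J_{n_c}$. The complex $C(\bar T)$ depends only on $c$, and the second factor acts trivially on it.

So the mapping cone of stabilization on the $d$th quotient is a sum of complexes
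$$C_*(J_c;C(\bar T))\otimes C_*(J_1\wr\Sigma_r,\,J_1\wr\Sigma_{r-1}),$$
where the second factor means $\Z$ if $r=0$. The first factor has no homology below dimension $d$, by Lemma \ref{local}. The second has none below dimension $r/2$, by homological stability for wreath products \cite{RWW}. By \eqref{rank}, $d+r/2\ge n/2$, and the theorem follows.
\end{proof}

\section{The computation of $H_*(\Aut(G*F_\infty))$}\label{free}

Let $G_1,\dots,G_k$ be nontrivial freely indecomposable groups, none of them infinite cyclic. Put
$$\Lambda_n=G_1*\dots*G_k*F_n,\qquad A'=BG_1\sqcup\dots\sqcup BG_k,$$
and let $\ch=\hAut(A')$ be the monoid of homotopy equivalences of $A'$. By the Kurosh subgroup theorem, automorphisms of $\Lambda_n$ permute the conjugacy classes of the $G_i$. Killing the $G_i$ therefore gives a retraction $\Aut(\Lambda_n)\to\Aut(F_n)$.

\begin{theorem}\label{aut}
There is a map $B\Aut(\Lambda_\infty)\to B\ch$ which, together with this retraction, gives a homology equivalence
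$$B\Aut(\Lambda_\infty)\longrightarrow B\Aut(F_\infty)\times B\ch.$$
\end{theorem}

We apply \S\ref{attach} with trivial operator group and $m=1$ to the space $A=A'_+$. Let $\epsilon_a=e_a\sigma^{-1}\in\pi_0R(A)$. It is an idempotent by Theorem \ref{shrink}. Write $\epsilon_i$ for the one associated with the vertex of $BG_i$.

We need one further result from the literature. Let $\Gamma_{n,s}$ be the group of homotopy classes of equivalences of a connected graph of rank $n$, relative to $s\ge1$ points. Hatcher and Vogtmann \cite{HV2}, with a correction made jointly with Wahl, proved that the inclusion $\Aut(F_n)=\Gamma_{n,1}\to\Gamma_{n,s}$ is an isomorphism on $H_i$ for $n$ large compared with $i$. This inclusion is given by joining the new points to the basepoint by edges.

\begin{lemma}\label{touch}
Let $I\subset\pi_*R(A)$ be the ideal carried by the components of $\cm(A)$ in which the basepoint is joined by a path to $A'$. Then $(1-\epsilon_1)\cdots(1-\epsilon_k)$ annihilates $I$.
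\end{lemma}

\begin{proof}
For any simplicial set $S$, let $\cm^0(S)$ be the union of the components of $\cm(S_+)$ in which the basepoint is not joined to $S$. It is closed under products, and its complement is an ideal. So the projection $\cm(S_+)_+\to\cm^0(S)_+$ gives a map of commutative ring spectra
$$R(S_+)\longrightarrow R^0(S)=(H\Z\wedge\cm^0(S)_+)[\sigma^{-1}].$$
This is natural in $S$ and commutes with realizations.

Suppose first that $S$ is a finite set and $s\in S$. Let $I_s$ be the ideal carried by the components in which $s$ is joined to the basepoint. By Proposition \ref{model}, such a component has the form $B\Gamma_{n,t}\times Z$, where $t$ counts the points of $S_+$ joined to the basepoint and $\sigma$ acts on the first factor. By the theorem just quoted, every class in $I_s$ is a multiple of $e_s$. Thus $I_s$ is generated by $\epsilon_s$. The map on homotopy groups is the quotient by the sum of the $I_s$, so it is the localization at the elements $1-\epsilon_s$.

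By direct limits and Lemma \ref{real}, the same is true for $S=A'$. The kernel of the map on homotopy groups is then $I$, and the lemma follows.
\end{proof}

Let $Y_n$ be obtained from $A$ by joining the basepoint to each $BG_i$ with an edge and adding $n$ loops. Let $\Pi_n$ be the automorphism group of $Y_n$ in $\cy(A)$. The next lemma holds for arbitrary groups $G_i$.

\begin{lemma}\label{Pi}
The inclusion $\Aut(F_\infty)\to\Pi_\infty$ is a homology isomorphism.
\end{lemma}

\begin{proof}
Let $C(A)\subset\pi_*R(A)$ be the ideal carried by the connected spaces. By Proposition \ref{model} it is $\bigl(\bigoplus_nH_*(\Pi_n)\bigr)[\sigma^{-1}]$. We show by induction on $k$ that every $\epsilon_i$ acts as the identity on $C(A)$. There is nothing to prove if $k=0$.

Let $A_i$ be obtained from $A$ by shrinking $BG_i$ to the basepoint. Theorem \ref{shrink} gives an isomorphism $\epsilon_i\pi_*R(A)\to\pi_*R(A_i)$. It takes $\epsilon_iC(A)$ onto $C(A_i)$, because adding an edge from $BG_i$ to the basepoint makes a space connected exactly when shrinking $BG_i$ to the basepoint does. By induction, $\epsilon_i\epsilon_j=\epsilon_i$ on $C(A)$ for all $i$ and $j$. So the $\epsilon_i$ all act in the same way. Since $C(A)\subset I$, Lemma \ref{touch} shows that they act as the identity.

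Thus $C(A)=\epsilon_1\cdots\epsilon_k\,\pi_*R(A)$. By Theorem \ref{shrink} this maps isomorphically to $\pi_*R(*)$. The inverse is induced by $*\to A$ followed by multiplication by $\epsilon_1\cdots\epsilon_k$. Up to a power of $\sigma$, that is the map induced by the inclusions $\Aut(F_n)\to\Pi_n$.
\end{proof}

\begin{proof}[Proof of \ref{aut}]
Let $Z_n\subset\Map(A',Y_n)$ consist of the maps homotopic to an element of $\ch$ followed by the inclusion. Each $G_i$ is its own normalizer in $\Lambda_n$, and no two of them are conjugate. So the map $\ch\to Z_n$ is a bijection on components. On fundamental groups it is the product of the identity maps of the centers of the $G_i$. Both spaces have aspherical components, so it is a weak equivalence.

The monoid $\hAut_*(Y_n)\simeq\Aut(\Lambda_n)$ of pointed equivalences preserves $Z_n$, is transitive on its components, and commutes with the action of $\ch$. The Borel construction of its action on $Z_n$ is therefore a principal $\ch$-fibration over $B\Aut(\Lambda_n)$. The total space classifies the equivalences of $Y_n$ rel $A$. Their components are contractible, as $Y_n$ is aspherical and $(Y_n,A)$ is 1-dimensional. We obtain fibrations
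$$B\Pi_n\longrightarrow B\Aut(\Lambda_n)\longrightarrow B\ch,$$
compatible with stabilization.

The map in the theorem is a map of fibrations over $B\ch$. On fibers it is a left inverse to the inclusion in Lemma \ref{Pi}, and so is a homology equivalence. The Serre spectral sequence completes the proof.
\end{proof}

We now collect the results.

\begin{theorem}\label{main}
Let $G$ be any group.
\begin{enumerate}
\item There are equivalences
$$B\GL_\infty(G)^+\simeq\QS(BG_+),\qquad B\Phi_\infty(G)^+\simeq\QS.$$
In particular, $KN_i(G)\cong\pi_i^S(BG_+)$ for all $i\ge1$.
\item For $n\ge2i+2$, the inclusions $G\wr\Sigma_n\to\GL_n(G)$ and $\Sigma_n\to\Phi_n(G)$ induce isomorphisms on $H_i$.
\item If $G$ is finitely generated, with Grushko decomposition $G_1*\dots*G_k*F_m$, then
$$H_*(\Aut(G*F_\infty))\cong H_*\Bigl(\QS\times B\hAut\bigl(\textstyle\coprod_iBG_i\bigr)\Bigr).$$
\end{enumerate}
\end{theorem}

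\begin{proof}
By \cite{RW1}, the commutator subgroups of $\GL_\infty(G)$ and $\Phi_\infty(G)$ are perfect, and the plus constructions are the basepoint components of the group completions. So (1) follows from Corollaries \ref{GLinf} and \ref{Phi} and Galatius's theorem. Part (2) follows from these, Theorem \ref{stability}, and stability for wreath products. Part (3) follows from Theorem \ref{aut} and Galatius's theorem.
\end{proof}

In particular, $KN_i(G)\otimes\Q\cong H_i(G;\Q)$. The third homology of the universal central extension of the commutator subgroup of $\GL_\infty(G)$ is $KN_3(G)=\Z/24\oplus\pi_3^S(BG)$. For $G=1$ this is the group found in \cite{K2}.

The functor $X\mapsto H_1(X)$ on $G$-graphs gives homomorphisms $\GL_n(G)\to\GL_n(\Z G)$. They take $G\wr\Sigma_n$ to the monomial matrices with entries in $G$, and so we have the following.

\begin{cor}
The map $KN_i(G)\to K_i(\Z G)$ is the standard map $\pi_i^S(BG_+)\to K_i(\Z G)$. Its composite with the map to the Whitehead group, the $i$th homotopy group of the cofiber of $BG_+\wedge K(\Z)\to K(\Z G)$, is zero.
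\end{cor}

Here are three examples of part (3). If the $G_i$ are finite, then $B\ch$ has finite homotopy groups, so $\Aut(G*F_\infty)$ is rationally acyclic. If $G$ is the fundamental group of a closed hyperbolic surface, then $B\ch$ is the classifying space of its extended mapping class group. If $G=\Z^2$, then $\ch\simeq(S^1\times S^1)\rtimes\GL_2(\Z)$, with the usual integral linear group. For even $w\ge4$ we obtain
$$H^{2w-3}(\Aut(\Z^2*F_\infty);\Q)\cong H^1(\GL_2(\Z);\operatorname{Sym}^{w-2}\Q^2).$$
By the Eichler--Shimura theorem, this has the dimension of the space of cusp forms of level one and weight $w$.

Finally, let $M$ be a closed connected oriented 3-manifold, and let $M_1,\dots,M_k$ be its prime summands other than $S^3$ and $S^1\times S^2$. Put $G_i=\pi_1M_i$. Let $\ch_M$ be the union of the components of $\ch$ which are induced by orientation-preserving diffeomorphisms of $M_1\sqcup\dots\sqcup M_k$. Let $\mathrm{Mod}_n$ be the mapping class group, relative to a ball, of the connected sum of $M$ with $n$ copies of $S^1\times S^2$.

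\begin{cor}
There is an isomorphism
$$H_*(\mathrm{Mod}_\infty;\Z[1/2])\cong H_*(\QS\times B\ch_M;\Z[1/2]).$$
\end{cor}

\begin{proof}
We use two facts, for which see \cite[\S2]{HW2} and the references there. The kernel of the action of $\mathrm{Mod}_n$ on the fundamental group is an abelian group of exponent at most two, generated by twists along spheres. The group $\mathrm{Mod}_n$ is generated by these twists together with slides, flips of handles, interchanges of diffeomorphic summands, and diffeomorphisms of the summands.

Comparison with the standard generators of the automorphism group of a free product shows that the image of $\mathrm{Mod}_n$ is the preimage of $\pi_0\ch_M$. The map in Theorem \ref{aut} is a homology equivalence on the fibers over $B\ch$, so it remains one over the covering space $B\ch_M$. The kernel does not affect homology with 2 inverted.
\end{proof}

\end{document}
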